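\documentclass[12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\fa{\mathfrak{a}}
\def\fc{\mathfrak{c}}
\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}
\def\fs{\mathfrak{s}}
\def\G{\mathfrak{G}}
\def\B{\mathcal{B}}
\def\C{\mathcal{C}}
\def\D{\mathcal{D}}
\def\L{\mathcal{L}}
\def\O{\mathcal{O}}
\def\T{\mathcal{T}}
\def\Aa{\mathbb{A}}
\def\KK{\mathbb{K}}
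\def\kk{\Bbbk}
\def\del{\partial}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ini}{in}

\title{Lie subalgebras of vector fields in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Buzaglo and Ingalls proved that an infinite-dimensional Lie algebra of vector fields on an affine curve has finite codimension in the Lie algebra of all vector fields on another curve. We extend this theorem to varieties of any dimension. An infinite-dimensional primitive Lie algebra of vector fields descends to a ring of functions $A$, and it contains all double commutators of the derivations of its Cartan type which map $A$ into a certain nonzero ideal.

We then remove the primitivity hypothesis and describe an arbitrary Lie algebra of regular, rational or formal vector fields by a finite chain of ideals. We deduce that the noetherian ones are, up to finite-dimensional kernel and cokernel, the finite products of Krichever--Novikov algebras. In particular, the Sierra--Walton conjecture holds for all Lie algebras of vector fields.
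\end{abstract}

\maketitle

\section{Introduction}

Let $\kk$ be an algebraically closed field of characteristic zero, and let $\L_X = \Der(\O_X)$ be the Lie algebra of vector fields on a smooth affine variety $X$. Cartan's theory describes the formal closure of a subalgebra of $\L_X$ at a point, but it says little about which vector fields the subalgebra itself contains.

For a curve $C$, where $\L_C$ is called a \emph{Krichever--Novikov algebra}, this global problem was solved recently. Bell and Buzaglo \cite{BB} treated the affine line. Buzaglo and Ingalls \cite[Theorem 1.1]{BI} then showed that any infinite-dimensional subalgebra of $\L_C$ has finite codimension in $\L_D$ for some smooth affine curve $D$. They compare pole orders at the finitely many points at infinity, a method which is specific to curves.

Let $n = \dim X$. We call $\g \subseteq \L_X$ \emph{primitive} if there is a point $p \in X$ such that $\g$ spans the tangent space at $p$ and the fields vanishing at $p$ form a maximal subalgebra of $\g$. On a curve, every nonzero subalgebra is primitive. Finite-dimensional primitive algebras are studied in \cite{CLPT}. If $\g$ is primitive and infinite-dimensional, then its formal closure at $p$ contains, with codimension at most one, one of the simple Lie algebras $L = W_n$, $S_n$, $H_n$, $K_n$ of all, divergence-free, Hamiltonian or contact formal vector fields. We call $L$ the \emph{type} of $\g$. For an ideal $I$ of a ring $A$, let $\Der_I(A)$ be the Lie algebra of derivations of $A$ with image in $I$.

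\begin{theorem}[Theorem~\ref{thm:main}, Subsection~\ref{ss:geometric}]\label{thm:intro main}
Let $\g$ be an infinite-dimensional primitive subalgebra of $\L_X$, of type $L$. Then there exist a $\g$-stable subalgebra $A \subseteq \O_X$, with $\kk(X)$ finite over $\Frac(A)$, and a nonzero ideal $I$ of $A$ such that $\fc \coloneqq \Der_I(A) \cap L$ satisfies
$$[\fc,[\fc,\fc]] \subseteq \g \subseteq \Der(A).$$
Moreover, $[\fc,\fc] \subseteq \g$ in type $S$, and $\fc \subseteq \g$ in types $W$ and $K$.
\end{theorem}

On a curve the type is $W_1$ and nonzero ideals have finite codimension, so we recover the theorem of Buzaglo and Ingalls (Corollary~\ref{cor:curves}). In higher dimension, one cannot require $A$ to be finitely generated (Example~\ref{ex:not fg}).

In fact, we prove these inclusions for every dense subalgebra of $L$, algebraic or not. This lets us remove the primitivity hypothesis. Say that a Lie algebra $\g$ has \emph{finite rank} if $\g \subseteq \Der(Q)$ for a field $Q \supseteq \kk$ with $\dim_Q Q\g < \infty$. All subalgebras of $\L_X$, of $\Der(\kk(X))$ and of $W_n$ have finite rank.

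\begin{theorem}[Theorem~\ref{thm:chain}]\label{thm:intro chain}
A Lie algebra of finite rank has a finite chain of ideals in which each quotient is abelian, an order in a finite-dimensional simple Lie algebra over an extension of $\kk$, or a dense subalgebra of $W_n$, $S_n$, $H_n$ or $K_n$ over an extension of $\kk$. Quotients of the last kind satisfy the inclusions of Theorem~\ref{thm:main}.
\end{theorem}

Following Mathieu \cite{Mat1}, a Lie algebra is \emph{weakly noetherian} if $\dim \h/[\h,\h] < \infty$ for all its subalgebras $\h$. He proved that all subalgebras of a Krichever--Novikov algebra are finitely generated \cite[Theorem 15]{Mat1}. We show that vector fields in higher dimension give essentially no other examples.

\begin{theorem}[Theorem~\ref{thm:noetherian}]\label{thm:intro noetherian}
Let $\g$ be a finitely generated Lie algebra of finite rank. Then $\g$ is weakly noetherian if and only if there are smooth affine curves $D_1,\dots,D_r$, with $r \geq 0$, and a homomorphism $\g \to \L_{D_1} \times \dots \times \L_{D_r}$ with finite-dimensional kernel and cokernel.
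\end{theorem}

Sierra and Walton conjectured that $U(\g)$ is noetherian only if $\dim \g < \infty$, and proved this for the Witt algebra \cite{SW}. The known cases include subalgebras of Krichever--Novikov algebras \cite{Buz, BI}, subalgebras of $\L_{\Aa^n}$ of Gelfand--Kirillov dimension $n$ \cite{BB}, and perfect $\mathbb{Z}^n$-graded Lie algebras \cite{Mat1}.

\begin{corollary}[Corollary~\ref{cor:SW}]
If $\g$ is any infinite-dimensional subalgebra of $\L_X$, of $\Der(\kk(X))$ or of $W_n$, then $U(\g)$ is not noetherian.
\end{corollary}

Our method is to find elements of $U(\g)$ which act on a module of tensor fields as multiplication by functions. This idea is due to Razmyslov \cite{Raz88, Raz94}, who found a polynomial in the adjoint operators of $W_n$ whose values are functions. Mathieu \cite{Mat2} recently used it to reconstruct a curve from a simple Lie algebra. Type $W$ of Theorem~\ref{thm:intro main} is a short deduction from Razmyslov's work, and the new difficulty lies in the other three types. In types $S$ and $H$, no such polynomial exists (Example~\ref{ex:no module}). We use instead elements of $\g \otimes \g$ which vanish along the diagonal. They resemble the differentiators of Billig and Futorny \cite{BF}, and they act through squares of root vectors, as is familiar for the full polynomial Lie algebras (see, for example, \cite[Lemma 3.1]{HL}). For an unknown subalgebra they cannot be written down, and we obtain them from a counting argument (Proposition~\ref{prop:key}).

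Section~\ref{sec:prelim} collects background. In Section~\ref{sec:ring}, we define $A$ and state the main theorem in its general form, and Section~\ref{sec:examples} gives examples. Sections~\ref{sec:filtration} and \ref{sec:diagonal} construct the required tensors, and Section~\ref{sec:proof} finishes the proof of Theorem~\ref{thm:intro main}. Sections~\ref{sec:chain} and \ref{sec:noetherian} contain the proofs of Theorems~\ref{thm:intro chain} and \ref{thm:intro noetherian}.

\section{Preliminaries}\label{sec:prelim}

We fix the following notation.
\begin{itemize}
\item Varieties are irreducible and defined over $\kk$.
\item $\KK$ is an algebraically closed extension of $\kk$. Only $\KK = \kk$ is needed for Theorem~\ref{thm:intro main}.
\item $R = \KK[[t_1,\dots,t_n]]$, with maximal ideal $\fm$, and $\del_i = \del/\del t_i$.
\item $T = \bigoplus_i R\del_i$ and $V = T/\fm T$. Tensor operations on $T$ are taken over $R$.
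\end{itemize}

\subsection{Lie algebras of Cartan type}

The letter $L$ denotes one of the following simple Lie algebras over $\KK$.
\begin{itemize}
\item $W_n = T$, where $n \geq 1$.
\item $S_n$, the fields of divergence zero, where $n \geq 3$.
\item $H_n$, the fields preserving $\omega = dt_1 \wedge dt_2 + \dots + dt_{n-1} \wedge dt_n$, where $n \geq 2$ is even.
\item $K_n$, the fields preserving $\D = \ker \theta \subseteq T$, where $n = 2m+1 \geq 3$, the coordinates are named $p_i,q_i,z$, and $2\theta = dz + \sum_i (p_i\,dq_i - q_i\,dp_i)$.
\end{itemize}
In type $H$, we write $v_f$ for the Hamiltonian field of $f \in R$, with the sign for which $[x,y] = v_{\omega(x,y)}$ on $L$. In type $K$, we write $v_f$ for the unique element of $L$ with $\theta(v_f) = f$. This identifies $L$ with $T/\D \cong R$, and the bracket becomes
\begin{equation}\label{eq:contact}
[f,g] = (2f - \mathcal{E}f)g_z - f_z(2g - \mathcal{E}g) + \sum_i (f_{p_i}g_{q_i} - f_{q_i}g_{p_i}),
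\end{equation}
where $\mathcal{E} = \sum_i (p_i\del_{p_i} + q_i\del_{q_i})$.

Give $z$ degree $2$ and all other coordinates degree $1$. Then $L = \prod_{i \geq -d} L_i$, where $d = 2$ in type $K$ and $d = 1$ otherwise. In type $K$, a function of degree $j$ lies in $L_{j-2}$. The subalgebra $L_{\geq 0}$ consists of the fields vanishing at the origin, and $L/L_{\geq 0} = V$. Put $L_- = \bigoplus_{i<0} L_i$ and $\fl = [L_0,L_0]$. Thus $\fl$ is $\mathfrak{sl}_n$ in types $W$ and $S$, and a symplectic Lie algebra in types $H$ and $K$.

\begin{theorem}[Cartan; see \cite{GS, Gui70}]\label{thm:Cartan}
Let $\G \subseteq W_n$ be an infinite-dimensional closed subalgebra which surjects onto $V$, and suppose $\G \cap \fm T$ is a maximal subalgebra of $\G$. After a formal change of coordinates, either $\G = L$, or $\G = L \oplus \KK\sum_i t_i\del_i$ with $L$ of type $S$ or $H$. Furthermore, every infinite-dimensional simple linearly compact Lie algebra over $\KK$ is isomorphic to some $L$.
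\end{theorem}

\begin{definition}
A Lie $\kk$-subalgebra $\g \subseteq L$ is \emph{dense} if its $\KK$-span is dense in the $\fm$-adic topology.
\end{definition}

Until Subsection~\ref{ss:geometric}, we fix a dense subalgebra $\g \subseteq L$ and elements $x_1,\dots,x_n \in \g$ which form an $R$-basis of $T$. The algebra $U(\g)$ is taken over $\kk$. We often use that a continuous $\KK$-multilinear map on $L$ is zero if it vanishes on $\g$.

\subsection{Tensor modules}

For a finite-dimensional continuous $L_{\geq 0}$-module $M$ over $\KK$, let
$$\T(M) \coloneqq \Hom_{U(L_{\geq 0})}(U(L),M).$$
We regard $L_0$-modules as $L_{\geq 0}$-modules on which $L_{>0}$ acts by zero. The following facts are standard \cite{Bla}. We have $\T(\KK) = R$ and $\T(V) = T$, and in type $K$ we have $\T(L_{-1}) = \D$. Each $\T(M)$ is a free $R$-module with fibre $M$ at the origin, and $\T$ is exact and compatible with tensor products and duals. We write $s(0) \in M$ for the value of $s \in \T(M)$ at the origin. By \emph{Frobenius reciprocity}, composing with $s \mapsto s(0)$ identifies $L$-maps into $\T(M)$ with $L_{\geq 0}$-maps into $M$.

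For a subset $N \subseteq \T(M)$, let $N(0)$ be the $\KK$-span of its values at the origin.

\begin{lemma}\label{lem:fibre}
Let $N \subseteq \T(M)$ be a $\g$-stable $\kk$-subspace. Then $N(0)$ is an $L_{\geq 0}$-submodule of $M$, and $N \subseteq \T(N(0))$. In particular, if $N \neq 0$ and $M$ is irreducible, then $N$ contains an $R$-basis of $\T(M)$.
\end{lemma}
\begin{proof}
The closure of $\KK N$ is an $L$-submodule whose set of values is $N(0)$. Hence $N(0)$ is a submodule. An element $s \in N$ sends $u \in U(L)$ to $(us)(0)$, which lies in $N(0)$.
\end{proof}

\begin{lemma}\label{lem:stable algebra}
Suppose $\fl \neq 0$, and let $M$ be a finite-dimensional irreducible $\fl$-module. A nonzero $\fl$-stable associative subalgebra $\C \subseteq \End M$, not assumed unital, equals $\KK$ or $\End M$.
\end{lemma}
\begin{proof}
The radical $J$ of $\C$ is stable under derivations, so $JM$ is a proper $\fl$-submodule, and $J = 0$. The central idempotents of $\C$ are killed by $\fl$, so by Schur's lemma $\C$ is simple and contains $1$. Thus $\End M = \C \otimes \C'$, where $\C'$ is the commutant. Suppose neither factor is $\KK$. Then $\fl$ acts nontrivially on each, by inner derivations, so each contains the adjoint representation. The Casimir tensor is then a non-scalar invariant in $\End M$, contradicting Schur's lemma.
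\end{proof}

Finally, we need two results on polynomial identities. First, each matrix algebra has a multilinear \emph{central polynomial} over $\mathbb{Q}$, whose values are scalar and not all zero \cite{For}. The second is the following theorem of Razmyslov.

\begin{theorem}[{\cite[\S 12]{Raz94}}]\label{thm:Raz}
Let $\fs$ be a simple Lie algebra of finite dimension $r$ over $\KK$. There is a multilinear associative polynomial $f$, whose variables are partitioned into sets of size $r$ and which alternates in each set, such that the operators $f(\ad y_1,\ad y_2,\dots)$ on $\fs$, with $y_i \in \fs$, are scalar and not all zero.
\end{theorem}

We take $f$ to have rational coefficients. This is possible because the polynomials with these alternation properties are spanned by rational ones, and all of them take scalar values by Schur's lemma.

\section{Associating rings to subalgebras}\label{sec:ring}

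The next definition extends \cite[Definition 3.2]{BI} to any dimension.

\begin{definition}
The \emph{field of ratios} $F = F(\g)$ is the subfield of $\Frac(R)$ generated over $\kk$ by the coefficients $f_i$ of all elements $\sum_i f_ix_i$ of $\g$. A module $\T(M)$ is \emph{rational} if $\Frac(R) \otimes_R \T(M)$ has a $\g$-stable $F$-form.
\end{definition}

The identity $[y,\sum f_ix_i] = \sum y(f_i)x_i + \sum f_i[y,x_i]$ shows that $\g$ preserves $F$. Hence $T$ is rational, with $F$-form $F\g = \bigoplus_i Fx_i$. So are all modules obtained from $T$ by tensor operations and kernels of contractions.

\begin{lemma}\label{lem:D rational}
In type $K$, the $R$-module $\D$ is generated by $\D \cap F\g$. Consequently, $\D$ and $T/\D$ are rational, and $\theta(x)/\theta(y) \in F$ for all nonzero $x,y \in \g$.
\end{lemma}
\begin{proof}
For $y = \sum f_ix_i \in L$, the operator $h_y = \ad y - \sum f_i \ad x_i$ sends $v \in T$ to $-\sum v(f_i)x_i$. It is $R$-linear and preserves $\D$. Since $T/\D$ has rank one, the fields $[h_y,h_{y'}](x_j)$ lie in $\D$, and they lie in $F\g$ when $y,y' \in \g$. If $y \in L_0$, then $h_y(0)$ is the action of $y$ on $V$. As $\fl V = \D(0)$, density shows that the values of these fields, for $y,y' \in \g$, span $\D(0)$.
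\end{proof}

\begin{definition}
For an irreducible $L_0$-module $M$, let $A_M$ be the set of $a \in R$ such that some element of $U(\g)$ acts on $\T(M)$ as multiplication by $a$.
\end{definition}

This is a $\g$-stable $\kk$-algebra, and every $\g$-stable subspace of $\T(M)$ is an $A_M$-module. As the next result shows, one $R$-linear operator suffices to make $A_M$ large.

\begin{lemma}\label{lem:scalars}
Suppose $\T(M)$ is rational, and that some element of $U(\g)$ acts on it by an $R$-linear map which is not multiplication by an element of $\KK$. Then $\Frac(A_M) = F$, and there are $a_1,\dots,a_n \in A_M$ such that $\delta \coloneqq \det(x_i(a_j))$ is a unit of $R$.
\end{lemma}
\begin{proof}
We first show that $A_M \not\subseteq \KK$. Let $\C \subseteq \T(\End M)$ be the $\g$-stable algebra of $R$-linear operators induced by $U(\g)$. If $\C(0) = \KK$, then $\C = A_M$ by Lemma~\ref{lem:fibre}, and the claim holds. Otherwise $\dim M \geq 2$ and $\C(0) = \End M$, by Lemma~\ref{lem:stable algebra}.

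Let $c$ be a multilinear central polynomial for $\End M$. Its values on $\C$ lie in $A_M$. Assume, for a contradiction, that they are all constant. Then the same holds on the closure $\overline{\C}$ of $\KK\C$. As $\End M$ is simple, an element $b \in \overline{\C}$ satisfies $b(0) = 0$ if and only if
$$c(b'bb'',b_2,b_3,\dots) = 0 \quad \text{for all } b',b'',b_2,b_3,\ldots \in \overline{\C}.$$
This condition defines an $L$-submodule, which is zero by Lemma~\ref{lem:fibre}. So $\overline{\C}$ is a finite-dimensional $L$-module, isomorphic to $\End M$ over $L_0$. The simple algebra $L$ must act trivially on it, whereas $\fl$ acts nontrivially on $\End M$. This proves the claim.

Thus $dA_M$ is a nonzero $\g$-stable subspace of $T^* = \T(V^*)$. The module $V^*$ is irreducible except in type $K$, where its only proper nonzero submodule is $\KK\theta(0)$. An equation $da = f\theta$ gives $f\,\theta \wedge d\theta = 0$, and so $f = 0$. By Lemma~\ref{lem:fibre}, we get $(dA_M)(0) = V^*$ in all types, which provides $a_1,\dots,a_n$. Cramer's rule gives
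\begin{equation}\label{eq:Cramer}
\delta f_i \in \sum_j A_M\, y(a_j) \quad \text{for all } y = \sum_i f_ix_i \in T.
\end{equation}
Hence $F \subseteq \Frac(A_M)$. Conversely, $A_M$ preserves the $F$-form of $\T(M)$, so $A_M \subseteq F$.
\end{proof}

\begin{definition}\label{def:A}
Define an irreducible $L_0$-module by
$$M_0 \coloneqq \begin{cases}
V & \text{in type } W,\\
\text{the traceless part of } S^2V^* \otimes S^2V & \text{in type } S,\\
S^4V^* & \text{in type } H,\\
S^4\D(0)^* \otimes (V/\D(0))^{\otimes 2} & \text{in type } K.
\end{cases}$$
The \emph{ring associated to $\g$} is $A \coloneqq A_{M_0}$. For an ideal $I$ of $A$, put
$$\fc(I) \coloneqq \{y \in L \cap F\g \mid y(A) \subseteq I\}.$$
\end{definition}

The module $\T(M_0)$ is rational, each $\fc(I)$ is a Lie algebra, and $\g \subseteq \fc(A)$. We can now state the main result.

\begin{theorem}\label{thm:main}
We have $\Frac(A) = F$, and $A$ contains $n$ functions whose differentials are independent at the origin. There is a nonzero ideal $I$ of $A$ such that, with $\fc = \fc(I)$, the Lie algebra $\g$ contains $\fc$ in types $W$ and $K$, contains $[\fc,\fc]$ in type $S$, and contains $[\fc,[\fc,\fc]]$ in type $H$.
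\end{theorem}

In type $W$, the operator needed for Lemma~\ref{lem:scalars} is due to Razmyslov \cite{Raz88}. We include the derivation from Theorem~\ref{thm:Raz}.

\begin{proposition}\label{prop:W}
Let $L = W_n$, and let $f$ be the polynomial of Theorem~\ref{thm:Raz} for $\mathfrak{sl}_{n+1}$. The operators $f(\ad y_1,\ad y_2,\dots)$ on $T$, with $y_i \in \g$, are $R$-linear and do not all lie in $\KK$.
\end{proposition}
\begin{proof}
We first allow all $y_i \in L$. Since $\dim L_{-1} = n$ and $\dim L_0 = n^2$, a wedge product of $n^2+2n$ elements of $L$ has no component of negative degree. So each value $\phi$ of $f$ preserves $L_{\geq 0} = \fm T$. The elements $\phi(av) - a\phi(v)$, for all values $\phi$ and all $a \in R$, $v \in T$, therefore span an $L$-submodule of $\fm T$. It is zero by Lemma~\ref{lem:fibre}, so each $\phi$ is $R$-linear.

Some value is nonzero, because the projective vector fields form a copy of $\mathfrak{sl}_{n+1}$ in $L$. If all values on $\g$ were in $\KK$, then $f$ would define a nonzero continuous invariant multilinear form on $L$. Its kernel in the first variable would be a proper open ideal of $L$, which is impossible.
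\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
For $n = 1$, Razmyslov's identity is
$$\sum_{\pi \in \mathfrak{S}_3} \operatorname{sgn}(\pi) \ad(f_{\pi(1)}\del)\ad(f_{\pi(2)}\del)\ad(f_{\pi(3)}\del) = -2\operatorname{Wr}(f_1,f_2,f_3),$$
where $\operatorname{Wr}$ is the Wronskian. For $\g = \kk[t^2]t\del$, which is dense at $t = 1$, it shows that $A$ contains $\operatorname{Wr}(t,t^3,t^5) = 16t^6$.
\end{example}

\begin{example}\label{ex:no module}
In types $S$ and $H$, we have $\dv(ay) = y(a)$ for $y \in \g$. So no non-constant function multiplies $\g$ into itself. This is why we cannot define $A$ using the adjoint representation.
\end{example}

The last example shows that the curve $D$ of \cite{BI} cannot always be replaced by a variety.

\begin{example}\label{ex:not fg}
Let $B \subseteq \kk[s,t]$ be spanned by the monomials $s^it^j$ with $0 \leq j \leq \sqrt{2}\,i$, and let $\g = Bs\del_s + Bt\del_t \subseteq \L_{\Aa^2}$. Since $s,st \in B$, this algebra is dense in $W_2$ at the point $(1,1)$. Suppose $\Der_I(A') \subseteq \g \subseteq \Der(A')$, where $A'$ is finitely generated with fraction field $\kk(s,t)$ and $I \neq 0$.

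The first inclusion gives $I \subseteq B$. The ring $B$ is the intersection of $\kk[s^{\pm1},t^{\pm1}]$ with two valuation rings of rank one, so it is completely integrally closed, and hence $A' \subseteq B$. The second inclusion gives $Bs\del_s(a) \subseteq A'$ for all $a \in A'$, so $B$ is a finite $A'$-module. This is impossible, since $B$ is not a finitely generated algebra.
\end{example}

\section{Filtering \texorpdfstring{$L \otimes L$}{the tensor square}}\label{sec:filtration}

In this section and the next, $L$ has type $S$, $H$ or $K$. We let $L$ act diagonally on $L \otimes L = L \otimes_{\KK} L$, and write $\g^{(2)}$ for the image of $\g \otimes_\kk \g$. The component of degree $w$ of a tensor $\Theta$ is denoted $\Theta_w$. We also write
$$\beta(x \otimes y) = [x,y], \qquad \mu(x \otimes y) = xy \in U(L), \qquad \Theta' * \Theta = (\ad \mu(\Theta') \otimes 1)\Theta.$$

\begin{notation}
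Let $\Delta^w$ be the largest $L$-submodule of $L \otimes L$ whose elements have no components of degree less than $w$. Let $P_w$ be the $L_0$-module of $L_-$-invariant tensors of degree $w$.
\end{notation}

We have $\Delta^{-2d} = L \otimes L$, and $P_w \subseteq \Delta^w$ by the Poincar\'e--Birkhoff--Witt theorem. If $\Theta \in \Delta^w$, then $\Theta_w \in P_w$. Frobenius reciprocity therefore gives an $L$-map
$$\sigma_w \colon \Delta^w \to \T(P_w), \qquad \sigma_w(\Theta)(0) = \Theta_w,$$
with kernel $\Delta^{w+1}$. We call $\sigma_w(\Theta)$ the \emph{symbol} of $\Theta$. The symbols coming from $\g$ form the $\g$-stable subspace
$$\Gamma_w \coloneqq \sigma_w(\g^{(2)} \cap \Delta^w) \subseteq \T(P_w).$$

\begin{lemma}\label{lem:symbols}
Let $\Theta \in \Delta^w$, $\Theta' \in \Delta^{w'}$ and $x \in L$.
\begin{enumerate}
\item The tensor $(\ad x \otimes 1)\Theta$ lies in $\Delta^{w-d}$. Its symbol is an $R$-linear function of $\sigma_w(\Theta)$, with value $(\ad x_{-d} \otimes 1)\Theta_w$ at the origin.\label{it:contract}
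\item The tensor $\Theta' * \Theta$ lies in $\Delta^{w+w'}$. Its symbol is an $R$-bilinear function of the two symbols, with value $\Theta'_{w'} * \Theta_w$ at the origin.\label{it:star}
\item For each $L_0$-module $M$, there is an $L_0$-map $\mu_M \colon P_0 \to \End M$ such that, if $w = 0$, then $\mu(\Theta)$ acts on $\T(M)$ as the $R$-linear operator $\T(\mu_M)(\sigma_0(\Theta))$.\label{it:mu}
\item In type $K$, if $w = -2$, then $\theta(\beta(\Theta))$ is an $R$-linear function of $\sigma_{-2}(\Theta)$.\label{it:beta}
\end{enumerate}
\end{lemma}
\begin{proof}
Consider \eqref{it:mu}. The module $\T(M) \cong \Hom(U(L_-),M)$ is a product of homogeneous components of non-negative degree, with $M$ in degree zero. For $\Xi \in P_0$, let $\mu_M(\Xi)$ be the action of $\mu(\Xi)$ in degree zero. The two maps
$$\Theta \otimes s \mapsto \mu(\Theta)s, \qquad \Theta \otimes s \mapsto \T(\mu_M)(\sigma_0(\Theta))\,s$$
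from $\Delta^0 \otimes \T(M)$ to $\T(M)$ are $L$-equivariant, and both have value $\mu_M(\Theta_0)s(0)$ at the origin. They coincide by Frobenius reciprocity.

The other operations are also $L$-equivariant and additive on degrees, which gives the memberships in \eqref{it:contract} and \eqref{it:star}. In lowest degree they induce $L_0$-maps
$$L_{-d} \otimes P_w \to P_{w-d}, \qquad P_{w'} \otimes P_w \to P_{w+w'}, \qquad P_{-2} \to L_{-2}.$$
Applying $\T$ gives $R$-linear maps, and these compute the operations by Frobenius reciprocity, as before.
\end{proof}

We now describe $P_w$, using primes for the coordinates on the second factor.

In type $S$, the space $P_w$ consists of the tensors $\sum f_{ij}(t-t')\,\del_i \otimes \del_j$, with $f_{ij}$ homogeneous of degree $w+2$, which are divergence-free in each factor. Thus $P_w = P_w' \oplus P_w''$, where the summands are the traceless parts of $S^{w+2}V^* \otimes S^2V$ and $S^{w+2}V^* \otimes \Lambda^2V$. Both are irreducible, and the flip of $L \otimes L$ acts on them by $(-1)^w$ and $(-1)^{w+1}$, respectively. We have $M_0 = P_0'$.

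In type $H$, we use $\omega$ to write an element of $P_0$ as $\sum f_{ij}(t-t')\,dt_i \otimes dt_j'$, with $f_{ij}$ quadratic. It is closed in both factors exactly when $\del_kf_{ij}$ is symmetric in $i,j,k$. Hence $P_0 = S^4V^* = M_0$.

In type $K$, the space $P_w$ consists of the polynomials of degree $w+4$ in the invariants
$$\xi_i = p_i - p_i', \qquad \eta_i = q_i - q_i', \qquad \zeta = z - z' - \sum_i (p_iq_i' - q_ip_i')$$
of the Heisenberg algebra $L_-$, where $\deg \zeta = 2$. The flip changes the sign of each invariant. The module $M_0 \subseteq P_0$ is the space of quartics in the $\xi_i$ and $\eta_i$.

Let $E \in \fl$ be the long root vector $t_1\del_2$ in types $S$ and $H$, and $p_1^2$ in type $K$. For every $L_0$-module $M$ we have, in the respective cases,
\begin{equation}\label{eq:square}
\mu_M\big((t_1-t_1')^2\,\del_2 \otimes \del_2\big) = -2E^2, \qquad \mu_M(\xi_1^4) = 6E^2.
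\end{equation}
Indeed, the factors occurring in each tensor commute, and a factor of negative degree kills the degree zero part of $\T(M)$. The tensors in \eqref{eq:square} generate $M_0$ under $\fl$. Therefore the restriction of $\mu_M$ to $M_0$ depends only on the action of $\fl$ on $M$.

\section{Tensors vanishing along the diagonal}\label{sec:diagonal}

The goal of this section is the following result.

\begin{proposition}\label{prop:N0}
The space $N_0 \coloneqq \Gamma_0 \cap \T(M_0)$ is nonzero.
\end{proposition}

We view $L$ as a subspace of $R^e$, where $R^e = T$ in types $S$ and $H$, and $R^e = T/\D$ in type $K$. The bracket is a bidifferential operator on $R^e$ of total order at most $2$. For $x \in L$, the operator $\ad x$ is the sum of entrywise differentiation along $x$ and a matrix over $R$.

Now $L \otimes L \subseteq \KK[[t,t']]^{e^2}$. Let $\mathfrak{d}$ be the ideal generated by the $t_i - t_i'$. The \emph{order} of a nonzero tensor $\Theta$ is the largest $k$ such that its entries lie in $\mathfrak{d}^k$. Its \emph{initial form} $\ini \Theta$ is its class modulo $\mathfrak{d}^{k+1}$, which is a tuple of homogeneous polynomial functions of degree $k$ on $T$. Write $\iota_x$ for the derivative of such functions in the direction $x$. If $k \geq 1$, then
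\begin{equation}\label{eq:initial}
(\ad x \otimes 1)\Theta \equiv \iota_x \ini \Theta \pmod{\mathfrak{d}^k}.
\end{equation}
In particular, one of the operators $\ad x_i \otimes 1$ lowers the order by exactly one.

\begin{lemma}\label{lem:merge}
There is a constant $c$ with the following property. For every $\Theta \in L \otimes L$ of order $0$, there are products $u,u'$ of at most $c$ operators from $\ad \g$ such that $\beta((u \otimes u')\Theta) \neq 0$.
\end{lemma}
\begin{proof}
Let $\mathcal{N}_c$ be the space of tensors for which all these expressions vanish. By density we may replace $\g$ by $L$ in its definition, so $\mathcal{N}_c$ is an $L$-submodule. Suppose it contains a tensor of order $0$. Restriction to the diagonal is an $L$-map to the tensor module $R^e \otimes_R R^e$, so Lemma~\ref{lem:fibre} gives $\Theta \in \mathcal{N}_c$ with $\Theta_{-2d} \neq 0$.

Take $(v,g) = (\del_1,t_1^2\del_2)$ in types $S$ and $H$, and $(v,g) = (1,z^2)$ in type $K$. Since $L_{-d}$ is irreducible, an element of $U(L_0) \otimes U(L_0)$ of bounded degree sends $\Theta_{-2d}$ to $v \otimes v$. Apply this element to $\Theta$, followed by $1 \otimes \ad g$ and $\beta$. The component of degree $-d$ of the result is $[v,[g,v]] \neq 0$. For $c$ large enough, this is a contradiction.
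\end{proof}

The next proposition is the main step. Its last condition is needed only in type $K$.

\begin{proposition}\label{prop:key}
Let $y \in \g$ with $y(0) \neq 0$. Then there is a nonzero $\Theta \in \g^{(2)}$ of some order $k \geq 4$ such that $\iota_y^{k-3} \ini \Theta = 0$.
\end{proposition}
\begin{proof}
Assume not. By \eqref{eq:initial}, any nonzero $\Theta \in \g^{(2)}$ of order $k$ can then be brought to order $0$ by applying to its first factor at most $k$ copies of $\ad y$ and at most three operators $\ad x_i$. Lemma~\ref{lem:merge} now gives the following.
\begin{itemize}
\item[$(\dagger)$] There are products $u,u'$ of operators from $\ad \g$ with $\beta((u \otimes u')\Theta) \neq 0$, which together consist of at most $k$ copies of $\ad y$ and at most $2c+3$ further factors.
\end{itemize}

We construct alternating polydifferential operators $\psi_N \colon (R^e)^N \to R^e$ which map $\g^N$ into $\g$ and are nonzero on $\g^N$. Let $\psi_1$ be the identity. Given $\psi_N$, choose $f_1,\dots,f_N \in \g$ with $\psi_N(f_1,\dots,f_N) \neq 0$. For $f_0 \in \g$, consider
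$$\Theta = \sum_{i=0}^N (-1)^i\, \psi_N(f_0,\dots,\widehat{f_i},\dots,f_N) \otimes f_i \in \g^{(2)}.$$
Let $\ell = \lfloor \sqrt{2N} \rfloor$, and suppose the entries of $\Theta$ lie in $\mathfrak{d}^{\ell+1}$. Differentiating in $t'$ and restricting to the diagonal, we find that the jet $(\del^\alpha f_0)_{|\alpha| \leq \ell}$ is a $\Frac(R)$-linear combination of the jets of $f_1,\dots,f_N$.

This cannot hold for all $f_0 \in \g$. Indeed, the $\ell$-jets at the origin of elements of $L$ span a space of dimension at least $\binom{\ell+2}{2} > N$, as one sees from Hamiltonians in two variables, and the same is true for $\g$ by density. So we can choose $f_0$ such that $\Theta$ is nonzero of order at most $\ell$. Take $u,u'$ from $(\dagger)$ for this $\Theta$, and define
$$\psi_{N+1}(g_0,\dots,g_N) \coloneqq \sum_{i=0}^N (-1)^i\, [u\,\psi_N(g_0,\dots,\widehat{g_i},\dots,g_N),\,u'g_i].$$
This operator has the required properties.

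Choose formal coordinates in which $y = \del_n$, keeping the same basis of $R^e$. Then $\psi_N(g_1,\dots,g_N)$ is uniquely a combination, with coefficients in $R^e$, of monomials
$$\del^{\alpha_1}g_{1,j_1} \cdots \del^{\alpha_N}g_{N,j_N},$$
where $g_{i,j}$ is the $j$th entry of $g_i$. Call $\del_1,\dots,\del_{n-1}$ \emph{transversal}, and put $c' = 2c+5$. Passing from $\psi_N$ to $\psi_{N+1}$ adds at most $\sqrt{2N} + c'$ derivatives to a monomial. At most $c'$ of them are transversal, because $\ad y$ is $\del_n$ plus a matrix. Thus each monomial of $\psi_N$ has $O(N^{3/2})$ derivatives, of which at most $c'N$ are transversal.

Fix a monomial with nonzero coefficient. At least $N/2$ of its factors carry at most $2c'$ transversal derivatives. Since $\psi_N$ alternates, the pairs $(\alpha_i,j_i)$ are distinct. Hence at most $c''$ of these factors carry any given power of $\del_n$, where $c''$ is independent of $N$. The monomial therefore has at least
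$$\sum_{0 \leq i < N/2} \lfloor i/c'' \rfloor$$
derivatives. This grows quadratically in $N$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:N0}]
In types $S$ and $H$, the space $\Delta^w$ consists of the tensors of order at least $w+2$. Indeed, these form a submodule with no components of degree less than $w$. Conversely, repeated application of the operators $\del_i + \del_i'$ to a tensor of smaller order produces such a component. By Proposition~\ref{prop:key} and \eqref{eq:initial}, the space $\g^{(2)}$ contains tensors of orders $2$ and $3$. So $\Gamma_0 \neq 0$ and $\Gamma_1 \neq 0$. This settles type $H$.

In type $S$, each $\Gamma_w$ is stable under the flip, so it suffices to show that $\Gamma_0(0)$ contains a nonzero element of $P_0'$. The module $\Gamma_1(0)$ contains $P_1'$ or $P_1''$. In the first case we apply Lemma~\ref{lem:symbols}\eqref{it:contract}. In the second case the same lemma gives $P_{-1}'' \subseteq \Gamma_{-1}(0)$, and we take
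$$\Xi' = (t_1-t_1')(\del_2 \otimes \del_3 - \del_3 \otimes \del_2) \in P''_{-1}, \qquad \Xi = (t_3-t_3')^3(\del_1 \otimes \del_2 - \del_2 \otimes \del_1) \in P_1''.$$
The operator $\ad\mu(\Xi') = 2\ad(t_1\del_2)\ad \del_3 - 2\ad(t_1\del_3)\ad \del_2$ sends $f(t_3)\del_1$ to $-2f'(t_3)\del_2$ and kills $f(t_3)\del_2$. By Lemma~\ref{lem:symbols}\eqref{it:star}, the module $\Gamma_0(0)$ contains
$$\Xi' * \Xi = -6(t_3-t_3')^2\,\del_2 \otimes \del_2 \in P_0'.$$

In type $K$, choose $y \in \g$ with $T = Ry \oplus \D$, and let $\Theta$ be as in Proposition~\ref{prop:key}. In linear coordinates adapted to this decomposition, every monomial of $\ini \Theta$ has degree at least $4$ along $\D$. Hence some derivative of $\ini\Theta$ of order $k-4$ is nonzero on $\D$. As the $x_i$ span $T$, equation \eqref{eq:initial} gives a tensor in $\g^{(2)}$ of order $4$ whose initial form is nonzero on $\D$.

The tensors of order at least $4$ form a submodule with no components of negative degree, so they lie in $\Delta^0$. Reducing such a tensor modulo $\mathfrak{d}^5$ and restricting to $\D$ defines an $L$-map to $S^4\D^* \otimes (T/\D)^{\otimes 2} = \T(M_0)$. Its value at the origin is the component of degree zero, so this map is $\sigma_0$. Therefore $N_0 \neq 0$.
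\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:intro main}}\label{sec:proof}

\subsection{Constructing \texorpdfstring{$A$}{A}-modules}

In types $S$, $H$ and $K$, call an irreducible $L_0$-module $M$ \emph{good} if $E^2M \neq 0$. The module $M_0$ is good, since its highest weight is twice the highest root. We have $N_0(0) = M_0$ by Proposition~\ref{prop:N0}. By Lemma~\ref{lem:symbols}\eqref{it:mu} and \eqref{eq:square}, some element of $U(\g)$ therefore acts on $\T(M_0)$ by a non-scalar $R$-linear map. Together with Proposition~\ref{prop:W}, this shows that Lemma~\ref{lem:scalars} applies to $M_0$ in all four types. The first sentence of Theorem~\ref{thm:main} follows.

Next, we transfer the action of $A$ to other tensor modules.

\begin{lemma}\label{lem:good}
Let $L$ have type $S$, $H$ or $K$, and let $M$ be good.
\begin{enumerate}
\item Every nonzero $\g$-stable subspace $N \subseteq \T(M)$ contains a nonzero $\g$-stable $A$-module.\label{it:module}
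\item Let $M'$ be a semisimple $L_0$-module with $\T(M')$ rational and $\Hom_\fl(M,M') = 0$. Then some $b \in U(\g)$ acts injectively on $\T(M)$, and kills $\T(M'')$ whenever $M''$ is irreducible and, as an $\fl$-module, is trivial or a summand of $M'$.\label{it:separate}
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the $\Theta \in \g \otimes_\kk \g$ whose image lies in $\Delta^0$ and has symbol in $N_0$. Let $\B \subseteq U(\g)$ be the span of the nonempty products of the corresponding elements $\mu(\Theta)$. It is stable under $\ad \g$. By Lemma~\ref{lem:symbols}\eqref{it:mu}, each $b \in \B$ acts on $\T(M_1)$ by an $R$-linear operator $b_{M_1}$, for every $L_0$-module $M_1$.

The space $N_0$ is $\g$-stable, so it is an $A$-module. Hence, for $a \in A$ and $b \in \B$, there is $b' \in \B$ with $b'_{M_1} = ab_{M_1}$ for all $M_1$ simultaneously. Let $\C \subseteq U(\fl)$ be the non-unital algebra generated by the $\ad\fl$-module generated by $E^2$. By \eqref{eq:square}, the operators $b_{M_1}(0)$ span the image of $\C$ in $\End M_1$.

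For \eqref{it:module}, take $\B N \subseteq N$. It is nonzero because $\C N(0) = \C M \neq 0$.

For \eqref{it:separate}, Lemma~\ref{lem:stable algebra} shows that $\C$ acts on an irreducible $\fl$-module either as zero or irreducibly. A $\C$-isomorphism between two modules of the second kind spans an $\fl$-stable line, so it is an $\fl$-isomorphism. By the density theorem, some element of $\C$ acts as $1$ on $M$ and as $0$ on $M'$.

A spanning $\kk$-subspace of a finite-dimensional $\KK$-space is Zariski dense. So there is $b \in \B$ such that $b_M(0)$ is invertible and shares no eigenvalue with $b_{M'}(0)$. The characteristic polynomial $\chi$ of $b_{M'}$ has coefficients in $F$, since $\T(M')$ is rational. Let $a \in A$ be a common denominator for them. Then some element of $\B$ acts on every $\T(M_1)$ as $a\,b_{M_1}\chi(b_{M_1})$. This operator is injective for $M_1 = M$, and is zero when $M_1 = M'$ or $\fl M_1 = 0$. Finally, by \eqref{eq:square}, its vanishing is unaffected by twisting $M_1$ by a character of $L_0$.
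\end{proof}

\subsection{Elements of \texorpdfstring{$\g$}{g}}

Define differential operators $\Phi \colon R \to L$, of order at most two, by
\begin{align*}
\Phi_i(a) &= ax_i && \text{in type } W,\\
\Phi_{ij}(a) &= a[x_i,x_j] + x_i(a)x_j - x_j(a)x_i && \text{in type } S,\\
\Phi_{ijk}(a) &= v_f, \text{ where } f = x_i\big(a\,\omega(x_j,x_k)\big) + x_j\big(a\,\omega(x_i,x_k)\big), && \text{in type } H,\\
\Phi_i(a) &= v_{a\theta(x_i)} && \text{in type } K.
\end{align*}
In each type, at least one of them is nonzero. For elements $y = \sum f_ix_i$, $y' = \sum f_i'x_i$ and $y'' = \sum f_i''x_i$ of $L$, we have
\begin{equation}\label{eq:Phi}
\begin{aligned}
y &= \textstyle\sum \Phi_i(f_i) && \text{in types } W \text{ and } K,\\
[y,y'] &= \textstyle\sum \Phi_{ij}(f_if_j') && \text{in type } S,\\
[y,[y',y'']] + [y',[y,y'']] &= \textstyle\sum \Phi_{ijk}(f_if_j'f_k'') && \text{in type } H.
\end{aligned}
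\end{equation}
The last two formulas follow from $\sum x_i(f_i) = \sum x_i(f_i') = 0$, which says that $y$ and $y'$ are divergence-free, and from $[y,v_f] = v_{y(f)}$.

\begin{proposition}\label{prop:Phi}
There is a nonzero $h \in A$ such that $\Phi(hA) \subseteq \g$ for all the operators $\Phi$ above.
\end{proposition}
\begin{proof}
\emph{Type $W$.} The subspace $\g \subseteq \T(M_0)$ is $\g$-stable, so we can take $h = 1$.

\emph{Type $H$.} Let $N \subseteq S^2T$ be the $\kk$-span of the products $yy'$ with $y,y' \in \g$. The module $S^2V$ is good. By Lemmas~\ref{lem:good}\eqref{it:module} and \ref{lem:fibre}, the space $N$ contains the $A$-span of an $R$-basis of $S^2T$. This basis lies in $S^2_F(F\g)$, so it is an $F$-basis of that space. Clearing denominators gives $h \neq 0$ with $hA\,x_ix_j \subseteq N$ for all $i,j$. For each $k$, the additive map $S^2T \to L$ given by $ax_ix_j \mapsto \Phi_{ijk}(a)$ sends $N$ into $\g$, by \eqref{eq:Phi}.

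\emph{Type $S$.} The module $M = P_{-1}''$ has highest weight $\varpi_2 + \varpi_{n-1}$, so it is good and is not isomorphic to $M' = P_{-2}' = S^2V$. Choose $b$ by Lemma~\ref{lem:good}\eqref{it:separate}. If $\Theta$ is a symmetric tensor, then $\sigma_{-2}(\Theta) \in \T(M')$. Hence $b\Theta \in \Delta^{-1}$, and $\sigma_{-1}(b\Theta) \in \T(M)$ by symmetry. This symbol is nonzero when $\Theta$ is a nonzero element of $M$, because $b$ is injective on $\T(M)$. Thus the continuous bilinear map
$$(y,y') \mapsto \sigma_{-1}\big(b(y \otimes y' + y' \otimes y)\big)$$
is nonzero on $L$, and therefore on $\g$. By Lemma~\ref{lem:good}\eqref{it:module}, the space $\Gamma_{-1} \cap \T(M)$ contains a nonzero $\g$-stable $A$-module.

Applying Lemma~\ref{lem:symbols}\eqref{it:contract} with all $x \in \g$, we obtain a nonzero $\g$-stable $A$-module in $\Gamma_{-2} \cap \Lambda^2T$. The latter space is the $\kk$-span $N$ of the bivectors $y \wedge y'$ with $y,y' \in \g$. As in type $H$, we get $hA\,x_i \wedge x_j \subseteq N$ for some $h \neq 0$. The additive map $a\,x_i \wedge x_j \mapsto \Phi_{ij}(a)$ sends $N$ into $\g$, by \eqref{eq:Phi}.

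\emph{Type $K$.} Write $\Sigma^j$ for the space of forms of degree $j$ in the $\xi_i$ and $\eta_i$. The antisymmetric parts of $P_{-4},\dots,P_0$ are
$$0, \qquad \Sigma^1, \qquad \KK\zeta, \qquad \Sigma^3, \qquad \Sigma^2\zeta.$$
The module $M = \Sigma^2\zeta$ is the adjoint representation of $\fl$, so it is good. Take $M' = \D(0) \oplus S^3\D(0)$, for which $\T(M')$ is rational by Lemma~\ref{lem:D rational}, and choose $b$ by Lemma~\ref{lem:good}\eqref{it:separate}. Then $b^3$ maps antisymmetric tensors into $\Delta^0$, with symbols in $\T(M)$. Exactly as in type $S$, it follows that $\Gamma_0 \cap \T(M)$ contains a nonzero $\g$-stable $A$-module $N$. We have $N(0) = M$. Since $\ad 1 = 2\del_z$, Lemma~\ref{lem:symbols}\eqref{it:contract} gives $\xi_1^2 \in \Gamma_{-2}(0)$.

By \eqref{eq:contact}, we have $\ad p_1 = p_1\del_z + \del_{q_1}$ and $\ad p_1^2 = 2p_1\del_{q_1}$. Hence $\ad\mu(\xi_1^2) = -2Y^2$, where $Y = p_1\del_z - \del_{q_1}$. As $Y\xi_1 = 0$, $Y\eta_1 = -1$ and $Y\zeta = \xi_1$, we get
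$$\xi_1^2 * (\eta_1^2\zeta) = -4\zeta + 8\xi_1\eta_1.$$
Now $\beta(\xi_1\eta_1) = 0$ by symmetry, while
$$\beta(\zeta) = 2[z,1] - 2\sum_i [p_i,q_i] = -4-2m \neq 0.$$
So there are $\Theta' \in \g^{(2)} \cap \Delta^{-2}$ and $\Theta \in \g^{(2)} \cap \Delta^0$, with $\sigma_0(\Theta) \in N$, such that $y = \beta(\Theta' * \Theta)$ is a nonzero element of $\g$. By parts \eqref{it:star} and \eqref{it:beta} of Lemma~\ref{lem:symbols}, the function $\theta(y)$ depends $R$-linearly on $\sigma_0(\Theta)$. Since $N$ is an $A$-module, we get $A\theta(y) \subseteq \theta(\g)$. Take for $h$ a common denominator of the ratios $\theta(x_i)/\theta(y) \in F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $I = \delta hA$, with $\delta$ as in Lemma~\ref{lem:scalars} and $h$ as in Proposition~\ref{prop:Phi}. By \eqref{eq:Cramer}, every element of $\fc = \fc(I)$ has the form $\sum f_ix_i$ with $f_i \in hA$. So the expressions \eqref{eq:Phi} lie in $\g$ for all $y,y',y'' \in \fc$. This finishes types $W$, $K$ and $S$. In type $H$, we conclude using the following consequence of the Jacobi identity:
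$$3[y,[y',y'']] = \big([y,[y',y'']] + [y',[y,y'']]\big) - \big([y,[y'',y']] + [y'',[y,y']]\big).\qedhere$$
\end{proof}

\begin{remark}
The algebra $\fc(I)$ is large for every ideal $I \neq 0$. Put $\Psi(a) = \Phi(ha)$, and let $g \in I$ and $a \in A$. Since $\Psi$ has order at most two,
$$\Psi(g^3a) = 3g\Psi(g^2a) - 3g^2\Psi(ga) + g^3\Psi(a) \in I\g.$$
Hence $\fc(I)$ contains $\Phi(hg^3A)$ for each $\Phi$.
\end{remark}

\subsection{Vector fields on varieties}\label{ss:geometric}

\begin{proof}[Proof of Theorem~\ref{thm:intro main}]
Take $\KK = \kk$ and $R = \widehat{\O}_{X,p}$. A subalgebra of the closure $\G$ of $\g$ which contains the isotropy subalgebra is open, so it is determined by its intersection with $\g$. Thus Theorem~\ref{thm:Cartan} applies to $\G$. Since $L$ is open in $\G$, the ideal $\h = \g \cap L$ of $\g$ is dense in $L$. Let $A$, $F$ and $I$ be given by Theorem~\ref{thm:main} for $\h$.

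We have $F \subseteq \kk(X)$, and this extension is finite because $A$ contains $n$ algebraically independent elements. Hence $\Der(A) \subseteq \Der(F) = F\h$, and $\fc(I) = \Der_I(A) \cap L$. In types $S$ and $H$, the action of $L$ on $\T(M_0)$ extends to $W_n$. As $\g$ normalizes $\h$, it follows in all types that $\g$ preserves $A$.

It remains to show that $A \subseteq \O_X$. The module $\T(M_0)$ is a quotient of some $T^{\otimes i} \otimes (T^*)^{\otimes j}$. The image in $\T(M_0)$ of the regular tensor fields on $X$ is a nonzero, finitely generated, torsion-free $\O_X$-module. It is stable under $U(\h)$, and hence under $A$. So $A$ is integral over $\O_X$, which is normal.
\end{proof}

For curves, we obtain \cite[Theorem 1.1]{BI}. We also record a statement about ideals, which is contained in \cite[Theorem 15]{Mat1}.

\begin{corollary}\label{cor:curves}
Let $C$ be a smooth affine curve, and let $\g \subseteq \L_C$ be infinite-dimensional. Then there is a smooth affine curve $D$ such that $\g$ and all its nonzero ideals have finite codimension in $\L_D$.
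\end{corollary}
\begin{proof}
The type is $W_1$. Let $D$ be the set of points of the smooth projective model of $F$ at which all elements of $A$ are regular. Its complement is finite, since $A \subseteq \O_C$, and some $a \in A$ has a pole at every point of the complement. Then $\O_D$ is finite over $\kk[a]$. So $A$ is finitely generated with normalization $\O_D$, and $\g \subseteq \L_D$ because derivations extend to the normalization \cite{Sei}. A nonzero ideal of $\g$ is $\g$-stable, so it is an $A$-submodule of $\L_D$. It has finite codimension because $\L_D$ is a finitely generated $A$-module of rank one.
\end{proof}

\section{Structure of Lie algebras of finite rank}\label{sec:chain}

We now drop primitivity, using Guillemin's Jordan--H\"older theorem.

\begin{theorem}[{\cite{Gui68}; see also \cite[Section 6]{BDK}}]\label{thm:Guillemin}
Let $\G$ be a linearly compact Lie algebra over $\KK$ with an open subalgebra containing no nonzero ideal of $\G$. Then there are closed ideals $\G = J_0 \supseteq \dots \supseteq J_k = 0$ such that each $J_i/J_{i+1}$ is either abelian, or a minimal closed ideal of $\G/J_{i+1}$ isomorphic to $\fs \mathbin{\widehat{\otimes}} \KK[[s_1,\dots,s_r]]$ for some $r \geq 0$ and some simple linearly compact $\fs$.
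\end{theorem}

By an \emph{order} in a Lie algebra over a field $F$, we mean an $A$-subalgebra which spans it over $F$, where $A$ is a $\kk$-algebra with fraction field $F$.

\begin{theorem}\label{thm:chain}
Let $\g$ have finite rank. There are ideals $\g = \g_0 \supseteq \dots \supseteq \g_k = 0$ of $\g$ such that each quotient $\fa = \g_i/\g_{i+1}$ is one of the following:
\begin{enumerate}
\item abelian;
\item an order in a finite-dimensional simple Lie algebra over an extension of $\kk$;\label{it:order}
\item a dense subalgebra of some $L$ over an extension of $\kk$, so that Theorem~\ref{thm:main} applies to $\fa$.\label{it:dense}
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\g \subseteq \Der(Q)$ with $\dim_Q Q\g < \infty$. If $\sum a_iy_i = \sum b_jy_j' = 0$ in $\Der(Q)$, then expanding the bracket of these two sums gives $\sum a_ib_j[y_i,y_j'] = 0$. So the kernel of $Q \otimes_\kk \g \to Q\g$ is a $Q$-subalgebra of finite codimension, and it meets $\g$ trivially.

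Let $\KK$ be an algebraic closure of $Q$, and let $\mathfrak{k}_0 \subseteq \KK \otimes \g$ be the $\KK$-span of this kernel. Put $\mathfrak{k}_{j+1} = \{y \in \mathfrak{k}_j \mid [y,\g] \subseteq \mathfrak{k}_j\}$. The completion $\G$ of $\KK \otimes \g$ for this filtration satisfies the hypothesis of Theorem~\ref{thm:Guillemin}, and $\g$ embeds in $\G$ with dense $\KK$-span. Set $\g_i = \g \cap J_i$.

Suppose $\fa = \g_i/\g_{i+1}$ is not abelian. The closure of $\KK\fa$ in $J_i/J_{i+1}$ is a nonzero closed ideal of $\G/J_{i+1}$, so it is all of $\fs \mathbin{\widehat{\otimes}} \KK[[s_1,\dots,s_r]]$. Let $\KK'$ be an algebraically closed field containing this power series ring. Then $\fa$ embeds, with dense $\KK'$-span, in the completed scalar extension $\fs'$ of $\fs$ to $\KK'$. If $\fs$ is infinite-dimensional, then we are in case \eqref{it:dense}, by Theorem~\ref{thm:Cartan}.

Otherwise, let $f$ be the polynomial of Theorem~\ref{thm:Raz} for $\fs'$, and let $A \subseteq \KK'$ be the $\kk$-algebra generated by its values on $\fa$. Then $A\fa \subseteq \fa$. Choose a basis of $\fs'$ inside $\fa$, and substitute it in all but one of the alternating sets of $f$. This gives a nonzero multiple of the determinant whose values on $\fa$ lie in $A$. By Cramer's rule, $\Frac(A)\fa$ is spanned over $\Frac(A)$ by the chosen basis. It is therefore a form of $\fs'$, and we are in case \eqref{it:order}.
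\end{proof}

\section{Noetherian Lie algebras of vector fields}\label{sec:noetherian}

We first show that the only dense subalgebras which can be weakly noetherian come from curves. This requires a standard fact from differential algebra (compare \cite{Kol}), whose proof we recall.

\begin{lemma}\label{lem:differential}
Let $B$ be a domain with commuting $\kk$-derivations $\nabla_1,\dots,\nabla_n$, generated over $\kk$ by the derivatives $\nabla^\alpha b_i$ of finitely many elements $b_i$. Let $g \in B$ be nonzero. Then some localization of $B$ is a polynomial ring over a finitely generated $\kk$-algebra containing $g^{\pm1}$ and all the $b_i$.
\end{lemma}
\begin{proof}
Order the pairs $(\alpha,i)$ by $|\alpha|$ and then lexicographically. Call a pair \emph{principal} if $\nabla^\alpha b_i$ is algebraic over the ring generated by the earlier derivatives. In this case, let $\chi$ be a relation of least degree, and put $s_{\alpha,i} = \chi'(\nabla^\alpha b_i) \neq 0$. Differentiating the relation shows that, for $\gamma \neq 0$, the element $s_{\alpha,i}\nabla^{\alpha+\gamma}b_i$ is a polynomial in derivatives preceding $(\alpha+\gamma,i)$.

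By Dickson's lemma, all principal pairs have the form $(\alpha+\gamma,i)$ with $(\alpha,i)$ in a finite set of principal pairs. Let $s$ be the product of $g$ and the corresponding $s_{\alpha,i}$. Let $B_0$ be generated by $s^{-1}$ and a sufficiently long finite initial segment of the derivatives. Then $B[s^{-1}]$ is generated over $B_0$ by the later non-principal derivatives, and these are algebraically independent over $B_0$.
\end{proof}

\begin{proposition}\label{prop:trdeg}
If a dense subalgebra $\g \subseteq L$ is weakly noetherian, then $F(\g)$ has transcendence degree one over $\kk$. In particular, $L = W_1$.
\end{proposition}
\begin{proof}
Take $a_1,\dots,a_n \in A$ with independent differentials at the origin, and let $\nabla_1,\dots,\nabla_n$ be the dual basis of $T$. The $a_i$ are algebraically independent, so it suffices to rule out transcendence degree at least two.

By Proposition~\ref{prop:Phi}, there is a nonzero differential operator
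$$\Psi(a) = \sum_{\alpha,i} c_{\alpha,i}\nabla^\alpha(a)\,\nabla_i, \qquad c_{\alpha,i} \in R,$$
with $\Psi(A) \subseteq \g$. Let $r$ be its order. After a general $\kk$-linear change of the $a_i$, we may assume that $g = c_{(r,0,\dots,0),i_0}$ is nonzero for some $i_0$. Suppose there is $b \in A$ such that $a_1$ and $b$ are algebraically independent over $\kk$.

Let $B \subseteq R$ be generated over $\kk$ by all derivatives of $a_1$, $b$ and the $c_{\alpha,i}$. Consider the homomorphisms $\epsilon \colon B \to \kk$ with $\epsilon(g) \neq 0$. By Lemma~\ref{lem:differential} and Chevalley's theorem, the points $(\epsilon(a_1),\epsilon(b))$ cover a dense open subset of $\kk^2$. Choose $\lambda \in \kk$ such that infinitely many of them have first coordinate $\lambda$, and put $s = a_1 - \lambda$. Then the elements $gb^j$, for $j \geq 0$, are linearly independent in $B/sB$.

Let $\h_k = \g \cap \bigoplus_i s^kB\nabla_i$. Then $[\h_2,\h_2] \subseteq \h_3 \subseteq \h_2$. The element $\Psi(s^{r+2}b^j)$ lies in $\h_2$, and its coefficient of $\nabla_{i_0}$ is congruent to $\frac{1}{2}(r+2)!\,s^2gb^j$ modulo $s^3B$. So $\h_2/\h_3$ is infinite-dimensional, and $\g$ is not weakly noetherian.
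\end{proof}

\begin{theorem}\label{thm:noetherian}
For a Lie algebra $\g$ of finite rank, the following are equivalent.
\begin{enumerate}
\item Every subalgebra of $\g$ is finitely generated.\label{it:strong}
\item $\g$ is finitely generated and weakly noetherian.\label{it:weak}
\item There are smooth affine curves $D_1,\dots,D_r$, with $r \geq 0$, and a homomorphism $\g \to \L_{D_1} \times \dots \times \L_{D_r}$ with finite-dimensional kernel and cokernel.\label{it:product}
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly \eqref{it:strong} implies \eqref{it:weak}. Property \eqref{it:strong} passes to subalgebras and extensions, and it holds for each $\L_D$ by \cite[Theorem 15]{Mat1}. So \eqref{it:product} implies \eqref{it:strong}.

Assume \eqref{it:weak}, and take the chain of Theorem~\ref{thm:chain}. Each quotient $\fa = \g_i/\g_{i+1}$ is weakly noetherian. If $\fa$ is abelian, it is finite-dimensional. If $\fa$ is an order over $A$, then $Ay$ is an abelian subalgebra for each $y \in \fa$. So the domain $A$ is finite-dimensional, which gives $A = \kk$ and $\dim \fa < \infty$.

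By Proposition~\ref{prop:trdeg}, each remaining quotient $\fa$ is dense in $W_1$, and its ring $A$ has transcendence degree one. Let $A_0 \subseteq A$ be the $\kk$-algebra generated by the values on $\fa$ of the polynomial $f$ of Proposition~\ref{prop:W}. These values are functions because $n = 1$, and they are not all constant. Regard $A_0$ as a subalgebra of $\End_\kk(\fa)$. Since $f$ is multilinear, taking the commutator with a derivation of $\fa$ preserves $A_0$. We obtain a homomorphism
$$\varphi_i \colon \g \to \Der(A_0)$$
which kills $\g_{i+1}$. On $\fa$ it is the natural action of vector fields on functions, so it is injective there.

Let $a \in A_0$ be non-constant. The field $\Frac(A_0)$ is algebraic over $\kk(a)$, so the images of finitely many generators of $\g$ have the form $g\,\frac{d}{da}$, with $g$ in a fixed finite extension of $\kk(a)$. Hence $\varphi_i(\g) \subseteq \L_C$ for some smooth affine curve $C$. By Corollary~\ref{cor:curves}, there is a smooth affine curve $D_i$ such that $\varphi_i(\g)$ and its ideal $\varphi_i(\g_i)$ have finite codimension in $\L_{D_i}$.

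Let $\varphi$ be the product of the maps $\varphi_i$ over the infinite-dimensional quotients. For each such $i$ we have $\ker\varphi \cap \g_i \subseteq \g_{i+1}$, so $\ker\varphi$ is finite-dimensional. Furthermore, $\varphi_j(\g_i) = 0$ for $j < i$, while $\varphi_i(\g_i)$ has finite codimension in $\L_{D_i}$. This triangularity shows that the image of $\varphi$ has finite codimension.
\end{proof}

\begin{corollary}\label{cor:SW}
If $\g$ is an infinite-dimensional Lie algebra of finite rank, then $U(\g)$ is neither left nor right noetherian.
\end{corollary}
\begin{proof}
The antipode interchanges the two conditions, so suppose $U(\g)$ is left noetherian. Since $U(\g)\h \cap \g = \h$ for every subalgebra $\h$, all subalgebras of $\g$ are finitely generated. By Theorem~\ref{thm:noetherian}, some quotient of $\g$ has finite codimension in a Krichever--Novikov algebra. The enveloping algebra of that quotient is not noetherian \cite[Proposition 2.1 and Theorem 3.3]{Buz}, a contradiction.
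\end{proof}

The Lie algebra of Example~\ref{ex:not fg} is not finitely generated, and we do not know the answer to the following.

\begin{question}
Suppose $\g$ is finitely generated in Theorem~\ref{thm:intro main}. Can $A$ be chosen to be finitely generated?
\end{question}

\end{document}
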